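\documentclass[12pt]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}

\title{Local rates of convergence of the multivariate log-concave maximum likelihood estimator under misspecification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a sample in $\R^d$ is drawn from a density $f_0$ that is not log-concave, the log-concave maximum likelihood estimator converges to the log-concave density $f^*$ nearest to $f_0$ in Kullback--Leibler divergence. We study the rate of this convergence on the misspecified region $\{f^*\neq f_0\}$, for a generic smooth, light-tailed density that is strictly log-concave outside a compact set. For $2\le d\le4$, the $L_2$ error on this region is at most $n^{-2/(d+3)}$, up to a logarithmic factor. This is the usual rate for a twice differentiable density in dimension $d-1$. For $d=2,3$, the error has exact order $n^{-2/(d+4)}$ on every ball where $f^*=f_0$, so the estimator converges strictly faster where the model is wrong than where it is right. A normal scale mixture shows that the exponent $2/(d+3)$ cannot be improved, either for this estimator or, in a local minimax sense, for any other. All of our conditions concern $f_0$; no regularity of $f^*$ is assumed.
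\end{abstract}

\section{Introduction}

The behaviour of shape-constrained estimators outside their models was first understood for decreasing densities. \citet{Pat} showed that the Grenander estimator approaches the Kullback--Leibler projection of the true density at the global rate $n^{-1/3}$. \citet{Jan} then found that this rate comes from the region where the model is correct, and that at a misspecified point the rate is $n^{-1/2}$. She conjectured the same for univariate log-concave estimation, and left open the case of higher dimensions, which she described as `more mysterious'.

That case is of particular interest, because log-concavity gives an estimator $\hat f_n$ of a density on $\R^d$ that needs no tuning \citep{CSS}. Under correct specification, its global rates were obtained by \citet{KS} and \citet{KDR}, and its adaptation to polyhedral structure by \citet{FGKS}. The local minimax lower bound at a point of nonsingular curvature is $n^{-2/(d+4)}$ \citep{SW}.

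Much less is known under misspecification. \citet{CS} proved that $\hat f_n$ converges to the \emph{log-concave projection} $f^*$, which minimises the Kullback--Leibler divergence from the true density $f_0$. \citet{DSS} characterised $f^*$ when $d=1$, and \citet{BS} gave a global Hellinger bound of order $n^{-1/(4d)}$, up to logarithms, under moment conditions. Misspecification has also been studied for discrete distributions \citep{BJRP}, in univariate convex regression \citep{GS} and for finite-dimensional least squares \citep{FG}. We know of no local rate for $\hat f_n$ under misspecification when $d\ge2$.

In this paper we answer Jankowski's question, for $L_2$ loss, in dimensions two to four. Suppose that $f_0$ is smooth, has light tails and is strictly log-concave outside a compact set, and let
\[
U=\{x\in\R^d:f^*(x)\neq f_0(x)\}.
\]
Under a generic condition on the Hessian of $\log f_0$, our main result (Theorem~\ref{Thm:Main} below) gives
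\[
\|\hat f_n-f^*\|_{L_2(U)}=O_p\bigl(n^{-2/(d+3)}\log^2n\bigr),\qquad 2\le d\le4.
\]
For $d=2,3$, it also shows that the error on any ball outside $U$ has exact order $n^{-2/(d+4)}$. Misspecification therefore removes one dimension: in the plane, the rates are $n^{-2/5}$ on $U$ and $n^{-1/3}$ elsewhere. Theorem~\ref{Thm:Sharp} shows that the exponent is attained, so the parametric rate found by Jankowski does not extend to higher dimensions. For $d\ge5$ we obtain the exponent $2/(2d-1)$, which we do not claim to be sharp.

The reason for the gain is that $\log f^*$ is affine along a segment through almost every point of $U$. Ruled regions of this kind are familiar from other variational problems with a convexity constraint \citep{RC,CFZ}. There are two difficulties in exploiting them. First, the segments are unknown and may be arbitrarily short, and $\log f^*$ can have kinks even when $f_0$ is analytic. Second, the estimator is defined globally, so the larger errors outside $U$ might spread into $U$.

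For the first we use Macbeath regions \citep{ELR,BL}. We count them by a volume product argument in the spirit of \citet{AFM}, carried out with the logarithmic Laplace transform as in \citet{Kla}. For the second we join $\log f^*$ to $\log\hat f_n$ along a data-dependent surface. The device of joining convex functions by retaining supporting planes also appears in the work of \citet{CZ} on correctly specified convex regression.

Section~\ref{Sec:Geom} describes $f^*$ and shows that, on and near $U$, it is essentially no more complex than a log-concave function of $d-1$ variables. Section~\ref{Sec:Rates} localises the likelihood inequality and derives the rates. General facts about convex functions are proved in the Appendix.

\section{Geometry of the log-concave projection}
\label{Sec:Geom}

Throughout, $d\ge2$ and $f_0=e^{-u}$ is a positive density that is not log-concave. Let $H(x)$ be the Hessian of $u$, and let $\lambda(x)$ be its smallest eigenvalue. Lebesgue measure is denoted by $\mu$, and closed Euclidean balls by $B(x,\rho)$. We use the following conditions.
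\begin{enumerate}
\item[(A)] $H$ is locally Lipschitz, $\lambda>0$ outside a compact set, and $u(x)/\|x\|\to\infty$ as $\|x\|\to\infty$.
\item[(B)] For every compact $K$, we have $\mu\{x\in K:|\lambda(x)|\le s\}=O(s)$ as $s\searrow0$.
\end{enumerate}
Write $f^*=e^{-v}$ and $r=v-u=\log(f_0/f^*)$. As $f_0$ is positive, the convex function $v$ is finite everywhere, so $U=\{r\ne0\}$ is open. The function $v$ minimises $\Phi(g)=\int(gf_0+e^{-g})$ over convex $g$. Differentiating along a segment gives
\begin{equation}
\label{Eq:Opt}
\int(g-v)(f_0-f^*)\ge0
\end{equation}
whenever $g$ is convex and $g-v$ is bounded.

A \emph{face} is the set on which $v$ agrees with one of its supporting affine functions. If $v$ is differentiable at $x$, then $F(x)$ denotes the unique face containing $x$. For a face $F$, let $\check u$ be the greatest convex minorant of $u|_F$, and put $\omega(F)=\sup_F(u-\check u)$.

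\begin{prop}
\label{Prop:Structure}
Assume (A).
\begin{enumerate}
\item We have $v(x)/\|x\|\to\infty$ as $\|x\|\to\infty$. Every face is compact, and $r\ge0$ at its extreme points.
\item If $v$ is differentiable at $x$ and $F=F(x)$, then
\[
-\omega(F)\le r(x)\le(d+1)\frac{\max_Ff^*}{\min_Ff^*}\,\omega(F).
\]
If also $x\in U$, then $F$ contains a point where $r<0$, a point where $r=0$ and a point where $\lambda<0$.
\item The set $U$ is bounded, and \eqref{Eq:Opt} holds for every convex $g$ that is finite on a neighbourhood of a closed ball containing $U$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For each $a>0$ there is a $b$ such that $g(x)=a\|x\|-b\le u(x)$ for all $x$. The map $s\mapsto sf_0(x)+e^{-s}$ is strictly decreasing for $s\le u(x)$, so $\Phi(\max(v,g))<\Phi(v)$ unless $g\le v$. Hence $v$ is superlinear and its faces are compact.

Suppose that a supporting function $\ell$ touches $v$ only at $x$, and that $r(x)<0$. Then $\max(v,\ell+\epsilon)$ violates \eqref{Eq:Opt} for small $\epsilon>0$. Thus $r\ge0$ at the exposed points of the epigraph of $v$. These are dense in its extreme points \citep[Theorem~18.6]{Roc}, which include the extreme points of all faces.

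(b) On $F$, the function $v-\check u$ is concave, and it is non-negative by (a). Since $r\ge v-\check u-\omega(F)$, we obtain the lower bound. We also obtain
\begin{equation}
\label{Eq:Segment}
r(x+s(y-x))\ge(1-s)r(x)-\omega(F),\qquad y\in F,\ s\in[0,1].
\end{equation}

Let $v_\epsilon$ be the greatest convex minorant of $v$ with $v_\epsilon(x)\le v(x)-\epsilon$. On each ray from $x$, it follows the tangent line from $(x,v(x)-\epsilon)$ to the graph of $v$, and then equals $v$. So $v-v_\epsilon$ is non-negative, convex and eventually zero along the ray, and is therefore non-increasing. Let $\ell$ support $v$ at $x$. By differentiability, the slopes of these tangent lines exceed those of $\ell$ by at most some $m_\epsilon\to0$. The support of $v-v_\epsilon$ thus lies in the compact set $\{y:(v-\ell)(y)\le m_\epsilon\|y-x\|\}$, which shrinks to $F$ as $\epsilon\searrow0$.

Apply \eqref{Eq:Opt} to $v_\epsilon$ in polar coordinates, and on each ray write $v-v_\epsilon$ as a mixture of indicators of initial segments. This gives a point $y$ in the support of $v-v_\epsilon$ with
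\begin{equation}
\label{Eq:Ray}
\int_0^1(f_0-f^*)(x+s(y-x))\,s^{d-1}\,ds\le0.
\end{equation}
Letting $\epsilon\searrow0$, we may take $y\in F$. The upper bound follows from \eqref{Eq:Segment}, \eqref{Eq:Ray} and the inequality $f_0-f^*\ge f^*r$.

If $x\in U$, then \eqref{Eq:Ray} shows that $r<0$ somewhere on $F$, so $r$ also vanishes somewhere on $F$ by (a). Moreover $\omega(F)>0$, so $u$ is not convex on $F$, and $\lambda<0$ somewhere on $F$.

(c) Faces that meet the compact set $\{\lambda\le0\}$ have bounded slopes, so by (a) their union is bounded. By (b), it contains a dense subset of $U$. For the last claim, we may alter $g$ outside the ball so that it is convex and Lipschitz on $\R^d$. Now apply \eqref{Eq:Opt} to $\max(g,v-c)$ with $c$ large.
\end{proof}

We next measure the complexity of $v$. For a symmetric convex body $N$, let $aN$ be its dilate about its centre. A \emph{cell system} for a bounded Borel set $L$ is a finite family $(A_j,N_j,t_j)$ with these properties: the Borel sets $A_j$ partition $L$; each $A_j$ lies in the symmetric convex body $N_j$; on $3N_j$, the function $v$ is within $t_j$ of an affine function; and the overlap of the sets $3N_j$ is bounded in terms of $d$. Its \emph{size} and \emph{error} are
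\[
\nu=\sum_j\frac{\mu(A_j)}{\mu(N_j)}\qquad\text{and}\qquad\beta=\sum_jt_j^2\mu(N_j).
\]
We use two kinds of cell. The first is built from the Macbeath bodies
\[
M_t(x)=\{z:v(x+z)+v(x-z)-2v(x)\le t\}.
\]

For the second, call an open set $G$ \emph{admissible} if $G^c$ is compact, and $r=0$ and $\lambda>0$ on $G$. By Proposition~\ref{Prop:Structure}, the set $G_0=\{\lambda>0\}\setminus\overline U$ is admissible. Given $G$, fix $R_0$ with $G^c$ in the interior of $B(0,R_0)$, and put $K_i=B(0,R_0+i)$. Constants, including those in $\lesssim$ and $\asymp$, may depend on $f_0$ and $G$. Choose $c_0>0$ such that $c_0\lambda\le1$ and $c_0H$ is $\frac12$-Lipschitz on $K_5$. Set $D=0$ on $G^c$, and for $x\in G$ let
\begin{align*}
D(x)&=\min\Bigl\{c_0\lambda(x)^{3/2},\ \min_{y\notin G}\{(y-x)^\top H(x)(y-x)\}^{1/2}\Bigr\},\\
W(x)&=\{z:z^\top H(x)z\le D(x)^2\}.
\end{align*}
The function $D$ is continuous. If $x\in G\cap K_4$, then $W(x)\subseteq B(0,c_0\lambda(x))$. On $x+W(x)$ we therefore have $v=u$ and $H(x)/2\preceq H\preceq3H(x)/2$. The triangle inequality then gives, for $y\in x+W(x)/2$,
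\begin{equation}
\label{Eq:Slow}
D(x)/3\le D(y)\le2D(x),\qquad W(x)/4\subseteq W(y)\subseteq4W(x).
\end{equation}
Let $L_t=\{x\in K_4:D(x)^2\le t\}$. We always take $t<1/3$ so small that $L_{100t}$ lies in the interior of $K_0$. The next lemma is proved in the Appendix.

\begin{lemma}
\label{Lemma:Cells}
Assume (A), and let $G$ be admissible.
\begin{enumerate}
\item Every Borel set $L\subseteq L_t$ has a cell system with centres in $L$, with $t_j=t$ and $3N_j\subseteq L_{10t}$, and of size $\lesssim\int_L\mu(M_t(x))^{-1}dx$.
\item The set $K_2\setminus L_t$ has a cell system with centres $x_j$ in this set, with $t_j=D(x_j)^2$ and $3N_j=x_j+W(x_j)/16$, and of size $\lesssim\int_{K_2\setminus L_t}\mu(W(x))^{-1}dx$.
\end{enumerate}
\end{lemma}

We call these \emph{inner} and \emph{outer} cells respectively. Their number is governed by the set
\[
\Gamma=\{\lambda=0\}\cup\{\lambda<0,\ r=0\}\cup\{x\in\overline U:\lambda(x)>0,\ r(x)=0,\ \nabla u(x)\in\partial v(x)\},
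\]
which contains $\partial G_0$. We will show that $\Gamma$ behaves like a hypersurface. Since $H$ degenerates where $\lambda=0$, this is done in adapted norms. For $b>0$, put
\[
H_{x,b}=H(x)+\bigl\{2\max(-\lambda(x),0)+b^{1/3}\bigr\}I,\qquad|z|_{x,b}^2=z^\top H_{x,b}z/b.
\]
Then $\pm H(x)\preceq H_{x,b}$, and the smallest eigenvalue of $H_{x,b}$ is $|\lambda(x)|+b^{1/3}$. Below, points and levels $b$ range over bounded sets. Say that $x$ and $y$ are \emph{$b$-close} if $|x-y|_{y,b}\lesssim1$. In that case $\|x-y\|\lesssim b^{1/3}$, so $H_{x,b}\asymp H_{y,b}$. The relation is therefore symmetric and transitive, up to a change of constants.

To \emph{normalise at $(y,b)$} means to make an affine change of variables that sends $y$ to $0$ and $|\cdot|_{y,b}$ to $\|\cdot\|$, to subtract the tangent plane of $u$ at $y$ from both $u$ and $v$, and to divide both by $b$. After this, the Hessian of $u$ is bounded on each fixed ball, uniformly in $y$ and $b$.

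\begin{lemma}
\label{Lemma:Cover}
Assume (A) and (B), take $G=G_0$, and fix $b_0>0$. For $t\le b\le b_0$, there is a set $Y_b$ of $\lesssim b^{-(d-1)/2}\log^2(1/t)$ points such that every point of $\Gamma_b=\Gamma\cup(G\cap L_b)$ is $b$-close to a point of $Y_b$.
\end{lemma}

\begin{proof}
Let $Z_s=\{x\in K_4:|\lambda(x)|\le s\}$. If $x\in G\cap L_b$ and $\lambda(x)$ exceeds a large multiple of $b^{1/3}$, then $D(x)$ is attained at some $y\in\partial G\subseteq\Gamma$, and $|x-y|_{x,b}^2\le2$. It therefore suffices to treat $\Gamma\cup Z_s$ with $s\asymp b^{1/3}$.

Fix a small $c>0$, and for any bounded $s$ put $b'=cs^3$. If $y\in Z_s$, then the unit ball of $|\cdot|_{y,b'}$ about $y$ has volume $\gtrsim s^{(3d-1)/2}$, and $|\lambda|\lesssim s$ on it. By (B) and a packing argument, any subset of $Z_s$ is covered by $\lesssim(b')^{-(d-1)/2}$ such balls centred in that subset. This deals with $Z_s$ for $s\asymp b^{1/3}$.

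The rest of $\Gamma$ lies in $O(\log(1/t))$ sets $Z_s\setminus Z_{s/2}$ with $b'\ge b$. Take $y\in Z_s\setminus Z_{s/2}$ and normalise at $(y,b')$. Points at distance $O(\rho)$ are then $b$-close, where $\rho=(b/b')^{1/2}$. So it is enough to cover $\Gamma\cap B(0,1)$ by $\lesssim\rho^{1-d}\log(2/\rho)$ balls of radius $\rho$. We use the following fact, which is seen by projecting onto a hyperplane.
\begin{itemize}
\item[$(*)$] A $\rho$-separated set of diameter at most $\rho'\ge\rho$, whose differences all make an angle $\gtrsim1$ with a fixed direction, has $\lesssim(\rho'/\rho)^{d-1}$ points.
\end{itemize}
The avoided direction may depend on the initial point of the difference, since we can sort the points into boundedly many classes with nearly equal directions. If $c$ is small, then on $B(0,10)$ the sign of $\lambda$ is constant and the normalised Hessian is nearly constant.

\emph{Case (i): $\lambda(y)<0$.} There is a double cone of directions, of fixed aperture, along which $u$ is strictly concave on $B(0,10)$. If $r(x)=0$ and $p\in\partial v(x)$, then $r(x+z)>(p-\nabla u(x))^\top z$ for non-zero $z$ in this double cone with $\|z\|\le2$. The right-hand side is non-negative on a subcone of fixed aperture, which thus contains no other point of $\Gamma\cap B(0,1)$. Now apply $(*)$.

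\emph{Case (ii): $\lambda(y)>0$.} The Hessian of $u$ lies between $I/2$ and $2I$ on $B(0,10)$. Each $x\in\Gamma\cap B(0,1)$ is a limit of differentiability points in $U$, whose faces meet $\{\lambda<0\}$. Hence there are $p\in\partial v(x)$ and a unit vector $e$ such that $v(x+ae)=v(x)+ap^\top e$ for $0\le a\le2$. Put $q=p-\nabla u(x)$ and $\kappa=\|q\|$. Let $x+z$ be another point of $\Gamma\cap B(0,1)$, and put $a=\|z\|$.

First, $0=r(x+z)\ge q^\top z-a^2$. So if $a<\kappa/2$, then $z$ makes an angle of at least $\pi/3$ with $q$. Second, the tangent plane of $u$ at $x+z$ supports $v$, so
\[
-\|ae-z\|^2\le r(x+ae)\le\kappa a-a^2/4.
\]
So if $a\ge8\kappa$, then $\|e-z/a\|\ge1/3$.

Consider the points with $\kappa\in(\kappa_0/2,\kappa_0]$, where $\rho\le\kappa_0\le1$. By $(*)$ and the second observation, they are covered by $\lesssim\kappa_0^{1-d}$ sets of diameter less than $\kappa_0/4$. By $(*)$ and the first, those in each such set are covered by $\lesssim(\kappa_0/\rho)^{d-1}$ balls of radius $\rho$. The points with $\kappa\le\rho$ need only the second observation, and those with $\kappa>1$ only the first. Summing over dyadic $\kappa_0$ completes the proof.
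\end{proof}

\begin{prop}
\label{Prop:Size}
Assume (A), let $G$ be admissible, and put
\[
\nu(t)=\int_{L_t}\frac{dx}{\mu(M_t(x))}+\int_{K_2\setminus L_t}\frac{dx}{\mu(W(x))}.
\]
Then $\nu(t)\lesssim t^{-d/2}$. If (B) holds and $G=G_0$, then $\nu(t)\lesssim t^{-(d-1)/2}\log^5(1/t)$.
\end{prop}

\begin{proof}
Let $T$ be the smoothed gradient of $v$ at level $t$ given by Lemma~\ref{Lemma:Convex} in the Appendix. It is bounded on $K_4$, uniformly in $t$. The first claim follows from part (a) of that lemma and the bound $\mu(W(x))\gtrsim D(x)^d$.

Now take $G=G_0$, and let $b$ range over $t,2t,4t,\ldots$ If $x\in K_2$ and $b/2<D(x)^2\le b$, then $x\in\Gamma_b$ and $H_{x,b}\asymp H(x)$. So $W(x)$ is comparable to the unit ball of $|\cdot|_{x,b}$, and these $x$ contribute $\lesssim\#Y_b$ to the second integral. By Lemma~\ref{Lemma:Cover}, their sum over $b$ is of the required order.

For almost every $x\in L_t$, the function $v$ is differentiable at $x$ and $F(x)$ meets $\Gamma_t$. This is clear for $x\in G$. For $x\in U$, Proposition~\ref{Prop:Structure}(b) shows that $F(x)$ either meets $\{\lambda=0\}$, or lies in $\{\lambda<0\}$ and contains a zero of $r$. Almost every other $x$ belongs to $\Gamma$ itself, because $\nabla r=0$ almost everywhere on $\{r=0\}$.

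For such an $x$, let $m_b(x)$ be the largest of $\diam F(x)$, $\|\nabla v(x)\|$ and $\|T(x)\|$ after normalising at $(x,b)$. Since $H_{x,b}\preceq H_{x,2b}\preceq2^{1/3}H_{x,b}$, doubling $b$ divides $m_b(x)$ by a factor between $2^{1/3}$ and $2^{2/3}$. Also $m_1(x)\lesssim1$. So the first $b$ with $m_b(x)\le1$ is bounded by a constant, and either $b=t$ or $m_b(x)\ge1/2$. As $F(x)$ meets $\Gamma_b$, the point $x$ is $b$-close to some $y\in Y_b$. Assign $x$ to $(y,b)$.

Fix such a pair, normalise at it, and put $\tau=t/b$. The integral is unchanged, with $M_\tau$ in place of $M_t$. For the assigned points, $F(x)$, $\nabla v(x)$ and $T(x)$ all lie in a ball of fixed radius. We claim that these points contribute
\begin{equation}
\label{Eq:Claim}
\lesssim\tau^{-(d-1)/2}\log^2(1/t).
\end{equation}
The proposition follows on multiplying by $\#Y_b$ and summing over $b$. By Lemma~\ref{Lemma:Convex}(a), any set of assigned points of measure $\lesssim\tau$ satisfies \eqref{Eq:Claim}. This settles the case $b=t$. Otherwise each point falls into one of two cases.

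\emph{Case (i): $\|T(x)-\nabla v(x)\|\gtrsim1$.} These points have measure $\lesssim\tau$, by Lemma~\ref{Lemma:Convex}(b).

\emph{Case (ii): $\diam F(x)\gtrsim1$ or $\|\nabla v(x)-\nabla u(x)\|\gtrsim1$.} We show that those of these faces whose diameter is at most $2\sigma$ lie in a set of measure $\lesssim\sigma^2$. We may assume that $\sigma$ is small, so that the second alternative holds. On such a face $F$ we have $\omega(F)\lesssim\sigma^2$. A subgradient at a relative interior point of $F$ is also a subgradient at $x$, so $v$ is differentiable on the relative interior. Proposition~\ref{Prop:Structure}(b) and continuity give $|r|\lesssim\sigma^2$ on $F$.

At each $z\in F$, the subgradient $\nabla v(x)$ differs from $\nabla u(z)$ by $\gtrsim1$. Hence, for one of the $2d$ signed coordinate vectors $e$, we have $r(z+ae)\ge r(z)+ca$ for $0\le a\le c$, with a fixed $c>0$. Two points that have this property for the same $e$, satisfy $|r|\lesssim\sigma^2$ and lie on a line parallel to $e$ are at distance $\lesssim\sigma^2$ or at least $c$. Fubini's theorem gives the stated bound on the measure.

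In particular, the points with $\diam F(x)\le2\tau^{1/2}$ have measure $\lesssim\tau$. The others form $O(\log(1/t))$ classes with $\sigma<\diam F(x)\le2\sigma$. Applying Lemma~\ref{Lemma:Convex}(c) to each class proves \eqref{Eq:Claim}.
\end{proof}

\section{Local rates of convergence of the estimator}
\label{Sec:Rates}

Let $X_1,X_2,\ldots$ be independent with density $f_0$ and distribution $P$. Let $P_n$ be the empirical distribution of the first $n$, and write $Pg=\int g\,dP$. The log-concave maximum likelihood estimator is $\hat f_n=e^{-\hat v}$, where $\hat v$ is a polyhedral convex function that is finite on the convex hull of the data \citep{CSS}. Put $\Delta=\hat v-v$. Under (A), Theorem~4 of \citet{CS} gives $\sup|\hat f_n-f^*|\to0$ almost surely, so $\Delta\to0$ uniformly on compact sets. The empirical version of \eqref{Eq:Opt} states that
\begin{equation}
\label{Eq:OptHat}
\int\chi\,(f_0-\hat f_n)\le(P-P_n)\chi
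\end{equation}
whenever $\chi$ is bounded and $\hat v-\chi$ is convex. Our first lemma controls the right-hand side. Let $\Psi(a)$ equal $a$ if $d\le3$, $a\log^2n$ if $d=4$, and $a+a^{4/d}$ if $d\ge5$.

\begin{lemma}
\label{Lemma:Noise}
Consider a cell system of size $\nu$ for a subset of $K_2$. There is a random variable $\Xi\ge0$ with $\mathbb E\,\Xi\lesssim\Psi(\nu/n)$ such that, simultaneously for all families $J$ of cells and all convex $g$ that are finite on $\bigcup_{j\in J}3N_j$,
\[
\Bigl|\sum_{j\in J}(P_n-P)\{(g-v)\one_{A_j}\}\Bigr|^2\le\Xi\sum_{j\in J}\Bigl\{t_j^2\mu(N_j)+\int_{3N_j}(g-v)^2\Bigr\}.
\]
\end{lemma}

\begin{proof}
If $w$ is convex on $3N$, then
\begin{equation}
\label{Eq:Sup}
\sup_{2N}|w|\lesssim\frac1{\mu(N)}\int_{3N}|w|.
\end{equation}
To see this, centre $N$ at the origin and average over $z\in N$ in
\[
2w(x+z/2)-w(x+z)\le w(x)\le\{w(x+z)+w(x-z)\}/2.
\]
Let $\xi_j$ be the supremum of $|(P_n-P)(w\one_{A_j})|$ over convex $w:2N_j\to[-1,1]$. Write $g-v=(g-\ell_j)-(v-\ell_j)$, where $\ell_j$ is the affine approximation to $v$ on $3N_j$. Then \eqref{Eq:Sup} and the Cauchy--Schwarz inequality give the displayed bound with $\Xi=C\sum_j\xi_j^2/\mu(N_j)$.

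When $N_j$ is put in John position, the functions $w$ are uniformly Lipschitz on $N_j$. Their $\epsilon$-entropy there in the supremum norm is $\lesssim\epsilon^{-d/2}$ \citep{Bro}. Let $m_j=nP_n(A_j)$. Symmetrisation and Dudley's entropy bound \citep[Chapters~2.2 and~2.3]{VW}, truncated when $d\ge4$, give $\mathbb E\xi_j^2\lesssim n^{-2}\mathbb E\varphi(m_j)$. Here $\varphi(m)$ is $m$, $m\log^2n$ or $m^{2-4/d}$ according as $d\le3$, $d=4$ or $d\ge5$. Since $\mathbb Em_j\lesssim n\mu(A_j)$, the result follows for $d\le4$.

For $d\ge5$, we have $\mathbb E\varphi(m_j)\le\mathbb Em_j+(\mathbb Em_j)^{2-4/d}$. As $\mu(A_j)\le\mu(N_j)$, H\"older's inequality bounds the extra term by a multiple of
\[
n^{-4/d}\sum_j\Bigl\{\frac{\mu(A_j)}{\mu(N_j)}\Bigr\}^{4/d}\mu(A_j)^{1-4/d}\lesssim(\nu/n)^{4/d}.\qedhere
\]
\end{proof}

The next lemma constructs a competitor that agrees with $v$ near $G^c$ and with $\hat v$ further out. The transition is made where $\hat v$ is accurate. Where it is inaccurate, we enlarge the inner region, and the large error gained there pays for the extra cells.

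Fix $\theta=1/64$ and $\eta=\theta^2/200$. Let $\mathcal E_n$ be the event that $\sup_{K_5}|\Delta|$ is less than both $1$ and $\eta\inf_{K_4\setminus K_0}D^2$. Its probability tends to one.

\begin{lemma}
\label{Lemma:Glue}
Assume (A), and let $G$ be admissible. On $\mathcal E_n$, there are a set $\Omega_-$ with $L_{10t}\subseteq\Omega_-\subseteq K_1$ and a family $J$ of outer cells with the following properties, where $\mathcal I=\int_{\Omega_-}\Delta^2$.
\begin{enumerate}
\item $\sum_{j\in J}\bigl\{t_j^2\mu(N_j)+\int_{3N_j}\Delta^2\bigr\}\lesssim\mathcal I+t^2\mu(G\cap L_{Ct})$ for a constant $C$.
\item For every convex $g:\R^d\to\R$ with $|g-v|\le\eta t$ on $K_4$, there is a convex $\tilde g$ that lies between $g$ and $\hat v$ everywhere, equals $g$ on $\Omega_-$, and equals $\hat v$ outside $L_t\cup\bigcup_{j\in J}A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $S=\{z\in K_4:D(z)^2\ge t,\ |\Delta(z)|\ge\eta D(z)^2\}$ is a compact subset of $K_0$. Define
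\begin{gather*}
\Omega=L_{100t}\cup\bigcup_{z\in S}\{z+W(z)/2\},\\
\Omega_-=L_{10t}\cup\bigcup_{z\in S}\{z+\theta W(z)\},\qquad\Omega_+=\Omega\cup\bigcup_{x\in\partial\Omega}\{x+\theta W(x)\}.
\end{gather*}
Then $\Omega$ is compact and $\Omega_+\subseteq K_2$. Let $J$ consist of the outer cells that meet $\Omega_+$.

(a) For $z\in S$ we have
\begin{equation}
\label{Eq:Peak}
\int_{z+\theta W(z)}\Delta^2\gtrsim D(z)^4\mu(W(z)).
\end{equation}
Indeed, $v$ is within $a^2D(z)^2$ of its tangent plane $\ell$ at $z$ on $z+aW(z)$. It suffices to apply \eqref{Eq:Sup} to $\hat v-\ell$ on this set, with $a$ a small enough constant.

Let $j\in J$. By at most four applications of \eqref{Eq:Slow}, either $N_j\subseteq G\cap L_{Ct}$, or there is a $z_j\in S$ such that $D(z_j)\asymp D(x_j)$, the bodies $W(z_j)$ and $W(x_j)$ are comparable, and $x_j\in z_j+CW(z_j)$. Cells of the first kind contribute $\lesssim t^2\mu(G\cap L_{Ct})$ to $\sum t_j^2\mu(N_j)$.

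Now consider cells of the second kind. If $y\in z_j+\theta W(z_j)$, then $N_j$ occupies a fixed fraction of a fixed dilate of $y+W(y)$. This can happen for only boundedly many $j$. By \eqref{Eq:Peak}, these cells therefore contribute $\lesssim\mathcal I$. Finally, each point of $3N_j$ either lies in $L_t\cup S\subseteq\Omega_-$ or has $|\Delta|\lesssim t_j$. This proves (a).

(b) Let $x\in\partial\Omega$. Then $D(x)^2\ge100t$, so $x+\theta W(x)$ misses $L_{10t}$. It also misses $z+\theta W(z)$ for each $z\in S$. Otherwise \eqref{Eq:Slow} would place $x$ in $z+17\theta W(z)$, which is interior to $\Omega$. Thus $x+\theta W(x)$ misses $\Omega_-$, and on it both $g$ and $\hat v$ are within $4\eta D(x)^2$ of $v$.

Measure heights in units of $D(x)^2$, and let $\ell$ support either $g$ or $\hat v$ at $x$. For $y$ on the boundary of $x+\theta W(x)$, the lower bound on the Hessian of $v$ gives
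\[
(\ell-v)(y)\le2(\ell-v)\Bigl(\frac{x+y}2\Bigr)-(\ell-v)(x)-\frac{\theta^2}8\le12\eta-25\eta.
\]
So the concave functions $\ell-g$ and $\ell-\hat v$ are at least $-8\eta$ at $x$, and at most $-9\eta$ on this boundary. It follows that
\begin{equation}
\label{Eq:Below}
\ell<\min(g,\hat v)\quad\text{outside }x+\theta W(x).
\end{equation}

Let $w$ and $\hat w$ be the suprema of the supporting affine functions of $g$ and of $\hat v$ at points of $\partial\Omega$. Set $\tilde g=\max(g,\hat w)$ on $\Omega$, and $\tilde g=\max(w,\hat v)$ off $\Omega$. Since $w\le g$ and $\hat w\le\hat v$, this lies between $g$ and $\hat v$. By \eqref{Eq:Below}, it equals $g$ on $\Omega_-$ and $\hat v$ off $\Omega_+$.

It remains to check convexity. Moving the point of support along a segment towards $y$ cannot decrease the value at $y$ of a supporting function. So the function equal to $g$ on $\Omega$ and to $w$ elsewhere is the supremum of the supporting functions of $g$ at all points of $\Omega$, and is convex. In the same way, the function equal to $\hat w$ on $\Omega$ and to $\hat v$ elsewhere is convex. The maximum of these two functions is $\tilde g$.
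\end{proof}

We can now state the main result. Let $\gamma_d=2/(d+3)$ for $2\le d\le4$, and $\gamma_d=2/(2d-1)$ for $d\ge5$.

\begin{thm}
\label{Thm:Main}
Let $d\ge2$, and let $f_0$ satisfy (A) and (B).
\begin{enumerate}
\item $\|\hat f_n-f^*\|_{L_2(U)}=O_p(n^{-\gamma_d}\log^2n)$.
\item If $d\in\{2,3\}$ and $B$ is any ball of positive radius that is disjoint from $U$, then $n^{2/(d+4)}\|\hat f_n-f^*\|_{L_2(B)}$ and its reciprocal are both $O_p(1)$.
\end{enumerate}
\end{thm}

\noindent\textbf{Remark:} Condition (B) is generic. Multiplying $f_0$ by $e^{-a\|x\|^2/2}$ and renormalising adds $a$ to $\lambda$. The monotone function $s\mapsto\mu\{x\in K:\lambda(x)\le s\}$ is differentiable almost everywhere, so whatever $f_0$ is, (B) holds for almost every $a>0$. Condition (A) holds for every finite normal mixture in which one covariance matrix strictly exceeds the others in the positive definite order. By Fubini's theorem, our result covers almost every such mixture. It does not cover heavy tails or mixtures with a common covariance matrix, for which $U$ can be unbounded.

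\begin{proof}
Work on $\mathcal E_n$, with any admissible $G$. Take $g$ as in Lemma~\ref{Lemma:Glue}(b), with $\int(g-v)(f_0-f^*)=0$. Let $\chi=\hat v-\tilde g$ on $K_2$ and $\chi=0$ elsewhere. In \eqref{Eq:OptHat}, write
\[
f_0-\hat f_n=(f_0-f^*)+(f^*-e^{-g})+(e^{-g}-\hat f_n).
\]
Since $\chi=\hat v-g$ on $U$, Proposition~\ref{Prop:Structure}(c) gives $\int\chi(f_0-f^*)\ge0$. Since $\tilde g$ lies between $g$ and $\hat v$, we have $\chi(e^{-g}-\hat f_n)\gtrsim\chi^2$. Hence
\begin{equation}
\label{Eq:Basic}
c\int\chi^2\le(P-P_n)\chi+C\sup_{K_4}|g-v|^2.
\end{equation}

Now put $g=v$, so that $\int\chi^2\ge\mathcal I$ and $|\tilde g-v|\le|\Delta|$. Take any cell system for $L_t$ with $3N_j\subseteq L_{10t}$ and error $\beta$, and adjoin the outer cells. Apply Lemma~\ref{Lemma:Noise} to $\hat v$ and to $\tilde g$, on the cells for $L_t$ and those in $J$. With Lemma~\ref{Lemma:Glue}(a), this gives $\mathcal I^2\lesssim\Xi\{\mathcal I+\beta+t^2\mu(G\cap L_{Ct})\}$, and therefore
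\begin{equation}
\label{Eq:Local}
\mathcal I\lesssim\Xi+\beta+t^2\mu(G\cap L_{Ct}).
\end{equation}
With the inner cells of Lemma~\ref{Lemma:Cells} and $t=t_n\to0$, we conclude that
\begin{equation}
\label{Eq:Rate}
\int_{G^c}(\hat f_n-f^*)^2=O_p\bigl(t^2+\Psi(\nu(t)/n)\bigr).
\end{equation}

(a) Take $G=G_0$ and $t=n^{-\gamma_d}\log^2n$ in \eqref{Eq:Rate}. Proposition~\ref{Prop:Size} gives $\Psi(\nu(t)/n)\lesssim t^2$.

(b) Put $h=n^{-1/(d+4)}$. For the upper bound, let $G$ be the complement of a large closed ball, take $t=h^2$ in \eqref{Eq:Rate}, and use $\nu(t)\lesssim t^{-d/2}$.

For the lower bound, (B) allows us to shrink $B$ so that it is a compact subset of $G_0$. Place $\asymp h^{-d}$ disjoint balls $B(x_j,3ah)$ in $B$, and let $\ell_j$ be the tangent plane of $v$ at $x_j$. Choose the constant $a$ so that $v-\ell_j\ge3h^2$ on the boundary of $B(x_j,ah)$. Put
\[
\chi_j=(\ell_j+h^2-v)_+,\qquad\hat\chi_j=(\ell_j+h^2-\hat v)_+,\qquad V_j=n(P_n-P)\chi_j.
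\]
For $\epsilon\in(0,1)$, let $\mathcal A_j$ be the event that $|\Delta|\le\epsilon h^2$ on $B(x_j,2ah)$.

On $\mathcal A_j$, the function $\hat\chi_j$ vanishes outside $B(x_j,ah)$. As $\hat v+\hat\chi_j$ is convex, \eqref{Eq:OptHat} gives $n(P_n-P)\hat\chi_j\ge-C\epsilon$. Moreover, $\hat\chi_j-\chi_j$ belongs to a fixed class with envelope $\epsilon h^2\one_{B(x_j,ah)}$, whose supremum norm entropy at scale $sh^2$ is $\lesssim s^{-d/2}$. By Dudley's bound,
\[
\mathbb E\bigl\{\one_{\mathcal A_j}\,n|(P_n-P)(\hat\chi_j-\chi_j)|\bigr\}\lesssim(nh^{d+4})^{1/2}\int_0^\epsilon s^{-d/4}ds\lesssim\epsilon^{1/4}.
\]
Thus $\mathbb P(\mathcal A_j\cap\{V_j<-\epsilon^{1/8}\})\lesssim\epsilon^{1/8}$.

Fix $k$. By the Lindeberg--Feller theorem, any $k$ of the $V_j$ are asymptotically independent centred normal variables with variances $\asymp1$, uniformly in the choice of indices. So for small $\epsilon$ and large $n$, any $k$ of the $\mathcal A_j$ occur together with probability at most $2^{1-k}$. Group the indices into blocks of size $k$. By Markov's inequality, with probability at least $1-2^{2-k}$, at least half of the blocks contain an index for which $\mathcal A_j$ fails. For each such index, the argument for \eqref{Eq:Peak} gives $\int_{B(x_j,3ah)}\Delta^2\ge c_\epsilon h^{d+4}$. Then $\int_B\Delta^2\ge c_kh^4$. Since $\Delta\to0$ uniformly on $B$ and $k$ is arbitrary, the result follows.
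\end{proof}

Our final result shows that the exponent in part (a) is the right one for $d\le4$. The proof of its first part compares the likelihood gain of an explicit competitor with the gain available close to $v$, a strategy used for convex regression by \citet{KGGS}.

\begin{thm}
\label{Thm:Sharp}
Let $2\le d\le4$, and let $f_0$ be the density of $\frac12N(0,I)+\frac12N(0,\sigma_0^2I)$, with $\sigma_0>0$ sufficiently small. Then (A) and (B) hold, and:
\begin{enumerate}
\item With probability tending to one, $\|\hat f_n-f^*\|_{L_2(U)}\ge n^{-2/(d+3)}\log^{-8}n$.
\item Let $\mathcal F_n$ be the set of log-concave densities $f$ within Hellinger distance $n^{-2/(d+3)}$ of $f^*$ for which $f+f_0-f^*$ is a density with log-concave projection $f$. For large $n$, every estimator $\tilde f_n$ based on $n$ observations from $f+f_0-f^*$ satisfies
\[
\sup_{f\in\mathcal F_n}\mathbb E\|\tilde f_n-f\|_{L_2(U)}^2\gtrsim n^{-4/(d+3)}.
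\]
\end{enumerate}
\end{thm}

\begin{proof}
We begin by identifying $U$. By uniqueness, $f^*$ is radial. Put $m=f^*(0)$. The ball on which $f^*\ge m/e$ has volume at most $e/m$, so $v(x)\ge c_dm^{1/d}\|x\|-\log m-1$. Comparison with the standard normal density bounds $Pv$ uniformly in $\sigma_0\le1$, so $m$ is uniformly bounded. Hence $r(0)>0$ for small $\sigma_0$, and $f_0$ is not log-concave.

Regard $u$, $v$ and $r$ as functions of the radius $s$. Put $\kappa=\sigma_0^{-2}-1$ and $q=\sigma_0^{-d}e^{-\kappa s^2/2}$. Then $u'(s)\ge s$, and
\[
\frac{(1+q)^2}q\,u''(s)=2+q+q^{-1}+\kappa(1+q)-\kappa^2s^2.
\]
The right-hand side is strictly convex in $s^2$. So $\{u''<0\}$ is an interval $(s_1,s_2)$ whose ends are simple zeros of $u''$. This gives (A) and (B).

If $v'(0+)=0$, then $F(0)$ is a ball, possibly of radius zero. As $u$ is increasing, Proposition~\ref{Prop:Structure}(a) gives $r\ge0$ on this ball, which contradicts part (b) of that proposition. Thus $a=v'(0+)>0$, and the faces are radial segments. The face of every differentiability point near $0$ reaches $\{r<0\}$. So $v$ is affine on a maximal interval $[0,\rho]$, on which $r$ takes a negative value, and $r(\rho)\ge0$. Since $r$ is not concave there, $\rho>s_1$.

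Suppose that $\rho<s_2$. As $r$ is concave on $[0,s_1]$ and convex on $[s_1,s_2]$, it is negative somewhere in $[s_1,\rho)$, and hence positive on $(\rho,s_2]$. Consider the face of a differentiability point in $(\rho,s_2)$. On any part of it beyond $s_2$, the function $r$ is concave, and it is non-negative at the outer end. So $r\ge0$ on the whole face, which again contradicts Proposition~\ref{Prop:Structure}(b).

Thus $\rho\ge s_2$, and $U\subseteq B(0,\rho)$. By analyticity, $U$ has full measure in this ball. Take $G=G_0=B(0,\rho)^c$. On $G\cap K_4$ we have $\lambda(x)\gtrsim\|x\|-\rho$, so
\begin{equation}
\label{Eq:Shell}
L_t\subseteq B(0,\rho+Ct^{1/3}).
\end{equation}

Next, let $h=n^{-1/(d+3)}$. Choose $\asymp h^{1-d}$ disjoint caps of radius $h$ on the unit sphere. On each, place a copy $\zeta_j$ of a fixed smooth bump of height one, rescaled to width $h$ and odd under a reflection of the cap. For signs $\alpha=(\alpha_j)$ and a small constant $\epsilon>0$, put
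\[
\phi_j(x)=h^2\|x\|\zeta_j(x/\|x\|),\qquad\psi_\alpha=\epsilon\sum_j\alpha_j\phi_j.
\]
The function $\psi_\alpha$ is positively homogeneous, with Hessian $O(\epsilon/\|x\|)$. So $a\|x\|\pm\psi_\alpha(x)$ is convex. Since $v(x)-a\|x\|$ is convex, so is $v\pm\psi_\alpha$. Proposition~\ref{Prop:Structure}(c) now gives $\int\psi_\alpha(f_0-f^*)=0$.

(a) Let $t=h^{9/5}$, $t'=h^2\log^{-7}n$ and $B'=B(0,\rho-t')$. On $B'$, carry out the construction of Lemma~\ref{Lemma:Cells}(a) at level $t'$, with $v$ replaced by $+\infty$ outside $B(0,\rho)$. The resulting sets $3N_j$ lie in $B(0,\rho)$. The Macbeath body at $x\in B'$ contains a radial segment of length $\min(\|x\|,\rho-\|x\|)$ and an orthogonal $(d-1)$-dimensional ball of radius $\gtrsim(t'\|x\|)^{1/2}$. So this system has size $\lesssim(t')^{-(d-1)/2}\log n$, and its variable in Lemma~\ref{Lemma:Noise} satisfies $\Xi_1=O_p(h^4\log^{27/2}n)$.

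On $L_t\setminus B'$, use inner cells at level $t$. They are symmetric and lie in $L_{10t}$, so by \eqref{Eq:Shell} they lie in a shell of thickness $\lesssim t^{1/3}$. Their error is thus $\lesssim t^{7/3}=o(h^4)$, and the same bound holds for $t^2\mu(G\cap L_{Ct})$. By Proposition~\ref{Prop:Size}, the variable for these cells together with the outer cells satisfies $\Xi_2=O_p(h^{4.1}\log^7n)$. From \eqref{Eq:Local} we get $\mathcal I=O_p(h^4\log^{14}n)$.

Let $\alpha_j$ be the sign of $(P-P_n)(\phi_j\one_{B'})$. Each of these quantities is asymptotically normal with standard deviation $\asymp1/n$. So $(P-P_n)(\psi_\alpha\one_{B'})$ has mean $\gtrsim\epsilon h^4$. By the Efron--Stein inequality, its variance is $\lesssim h^4/n=o(h^8)$.

Apply \eqref{Eq:Basic} with $g=v+\psi_\alpha$. On $B'$ we have $\chi=\Delta-\psi_\alpha$. Since $|\tilde g-v|\le|\Delta|+|\psi_\alpha|$, Lemmas~\ref{Lemma:Noise} and~\ref{Lemma:Glue}(a) bound the contribution to $(P-P_n)\chi$ from outside $B'$ by $C\Xi_2^{1/2}(\mathcal I+h^4)^{1/2}=o_p(h^4)$. Therefore
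\begin{align*}
(c\epsilon-C\epsilon^2)h^4&\le(P-P_n)(\Delta\one_{B'})+o_p(h^4)\\
&\le C\Xi_1^{1/2}\bigl(t'+\|\Delta\|_{L_2(U)}\bigr)+o_p(h^4).
\end{align*}
For small $\epsilon$ the left-hand side is a positive multiple of $h^4$, while $\Xi_1^{1/2}t'=o_p(h^4)$. Hence $\mathbb P(\|\Delta\|_{L_2(U)}\le t')\to0$, which proves (a).

(b) Let $f_\alpha$ be the density proportional to $e^{-v-\psi_\alpha}$. By the reflection symmetry, its normalising constant does not depend on $\alpha$. For large $n$, the function $\bar f_\alpha=f_\alpha+f_0-f^*$ is a positive density comparable to $f_\alpha$. For any positive log-concave density $f$, Proposition~\ref{Prop:Structure}(c) gives
\[
\int\bar f_\alpha\log\frac{f_\alpha}f=\int f_\alpha\log\frac{f_\alpha}f+\int(-\log f-v)(f_0-f^*)\ge0.
\]
So $f_\alpha$ is the projection of $\bar f_\alpha$, and $f_\alpha\in\mathcal F_n$ when $\epsilon$ is small.

Changing $\alpha_j$ alters $f_\alpha$ only on the cone over the $j$th cap. The change in $f_\alpha$ is $\gtrsim\epsilon^2h^{d+3}$ in squared $L_2(U)$ norm. The change in $\bar f_\alpha$ is $\lesssim\epsilon^2h^{d+3}=\epsilon^2/n$ in squared Hellinger distance. Assouad's lemma \citep[Theorem~2.12]{Tsy} gives a risk $\gtrsim h^{1-d}h^{d+3}=h^4$.
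\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{Lemma:Cells}]
We first show that $Q=M_t$ satisfies
\begin{equation}
\label{Eq:SlowQ}
Q(x)/4\subseteq Q(y)\subseteq4Q(x)\quad\text{for }y\in x+Q(x)/16.
\end{equation}
After subtracting a supporting function at $x$, we have $0\le v\le at$ on $x+aM_t(x)$ for $0\le a\le1$. So $M_t(y)\supseteq M_t(x)/4$ whenever $y\in x+M_t(x)/4$. If $y\in x+M_t(x)/16$, it follows that $x\in y+M_t(y)/4$, and we may exchange $x$ and $y$. This argument also applies at interior points of the domain of a convex function that takes the value $+\infty$. By \eqref{Eq:Slow}, the family $Q=W$ satisfies \eqref{Eq:SlowQ} too.

For either family and the corresponding set $L$, choose a maximal set of points $x_j\in L$ such that the bodies $x_j+Q(x_j)/816$ are disjoint. It is finite, because their volumes are bounded below. For any $x\in L$, the body $x+Q(x)/816$ meets one of them. Then $Q(x)\subseteq16Q(x_j)$, so $x\in N_j=x_j+Q(x_j)/48$. Partition $L$ into Borel sets $A_j\subseteq N_j$.

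If $y\in3N_j$, then $x_j+Q(x_j)/816$ occupies a fixed fraction of $y+Q(y)$, which bounds the overlap. The bound on the size follows from \eqref{Eq:SlowQ}. A supporting function at $x_j$ is within $t_j$ of $v$ on $3N_j$.

Finally, let $x\in L_t$, and suppose that some $y\in K_4\cap\{x+M_t(x)/16\}$ has $D(y)^2>10t$. The lower bound on the Hessian gives $M_t(y)\subseteq W(y)/2$, so $x\in y+W(y)/8$. Then $D(x)^2>t$ by \eqref{Eq:Slow}, a contradiction. As $x+M_t(x)/16$ is connected and $L_{10t}\subseteq K_0$, it lies in $L_{10t}$.
\end{proof}

The last lemma concerns an arbitrary convex $v:\R^d\to\R$ with $v(x)/\|x\|\to\infty$. Let $v^\star$ be its convex conjugate, and let
\[
E(x,p)=v(x)+v^\star(p)-p^\top x
\]
be the height of $v$ at $x$ above its supporting plane of slope $p$. For $t\in(0,1]$, let $T(x)$ be the mean of the density in $p$ proportional to $e^{-E(x,p)/t}$. Under the normalisations of Section~\ref{Sec:Geom}, $T$ transforms like a gradient when $t$ is replaced by $t/b$. Constants below depend only on $d$, $R$ and $C_1$.

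\begin{lemma}
\label{Lemma:Convex}
\begin{enumerate}
\item We have $E(x,T(x))\le dt$, and for every Borel set $L$,
\[
\int_L\frac{dx}{\mu(M_t(x))}\lesssim t^{-d/2}\{\mu(L)\,\mu(T(L))\}^{1/2}.
\]
\item Let $\sigma,\tau>0$. The set of $x\in B(0,R)$ for which there are $p,p'\in B(0,R)$ with $\|p-p'\|\ge\sigma$ and $E(x,p),E(x,p')\le\tau$ has measure $\lesssim\tau/\sigma^2$. The same holds with the two arguments of $E$ exchanged.
\item Let $L$ be a Borel set of differentiability points with $T(L)\subseteq B(0,R)$. Suppose that their faces have diameter at least $\sigma$, and lie in a subset of $B(0,R)$ of measure at most $C_1\sigma^2$. Then
\[
\int_L\frac{dx}{\mu(M_t(x))}\lesssim t^{-(d-1)/2}\log(2/t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $V=E(x,\cdot)/t$ is convex with minimum zero, so $\int e^{-aV}\le a^{-d}\int e^{-V}$ for $0<a\le1$. Differentiating at $a=1$ shows that the mean of $V$ is at most $d$. Jensen's inequality gives the first claim.

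The derivative $T'(x)$ is $1/t$ times the covariance matrix of the density above. It is positive definite, so $T$ is injective. Let $Q=\{p:E(x,p)\le t\}$. The density is at most $e/\mu(Q)$, and normal laws maximise entropy for a given covariance matrix. Hence $\{\det T'(x)\}^{1/2}\gtrsim t^{-d/2}\mu(Q)$.

Subtract a supporting function, so that $v\ge v(x)=0$. The support function of $Q$ is $h_Q(z)=\inf_{a>0}\{v(x+az)+t\}/a$ \citep[p.~220]{Roc}. If $z\in\partial M_t(x)$, then $v(x\pm z)\le t$. Considering $a\le1$ and $a\ge1$ separately gives $h_Q(\pm z)\ge v(x\pm z)$, so $h_Q(z)+h_Q(-z)\ge t$. Thus $Q-Q$ contains $t$ times the polar of $M_t(x)$. By the Rogers--Shephard inequality and John's theorem, $\mu(Q)\mu(M_t(x))\gtrsim t^d$. We conclude that
\[
\mu(M_t(x))^{-1}\lesssim t^{-d/2}\{\det T'(x)\}^{1/2}.
\]
Now use the Cauchy--Schwarz inequality and the identity $\int_L\det T'=\mu(T(L))$.

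(b) We may assume that $\sigma\le2R$. Put $\sigma'=\sigma/(2d^{1/2})$. For each $x$ in the set, after exchanging $p$ and $p'$ if necessary, there are a coordinate $i$ and an integer $k$ with $p_i\le k\sigma'$ and $p_i'\ge(k+1)\sigma'$. There are $\lesssim1/\sigma$ possible pairs $(i,k)$. Since $E\ge0$, we always have
\[
(q-q')^\top(y-y')\ge-E(y,q)-E(y',q').
\]
So two points with the same pair $(i,k)$ on a line parallel to the $i$th axis are at distance at most $2\tau/\sigma'$. Apply Fubini's theorem. The argument is symmetric in the two arguments of $E$.

(c) For $a\in(0,1)$, let $\Lambda_a$ be the set of $q\in B(0,R)$ for which there are $y,y'\in B(0,R)$ with $\|y-y'\|\ge\sigma$ and $E(y,q),E(y',q)\le(d+1)t/a$. By (b), $\mu(\Lambda_a)\lesssim t/(a\sigma^2)$. We claim that
\begin{equation}
\label{Eq:Ends}
\mu\{x\in L:T(x)\notin\Lambda_a\}\lesssim a\sigma^2.
\end{equation}

Let $O$ be an open set that contains the faces and has measure at most $2C_1\sigma^2$. For each $x\in L$, the open set $\{E(\cdot,\nabla v(x))<\epsilon\}$ lies in $O$ when $\epsilon$ is small. By continuity of outer measure along increasing unions, we may assume that one $\epsilon\le t$ serves for all $x$. Countably many of these open sets cover $L$. For the same reason we may assume that finitely many do, with distinct slopes $p_1,\ldots,p_m$. The convex sets
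\[
O_i=\bigl\{y:E(y,p_i)<\epsilon,\ E(y,p_i)\le E(y,p_j)\text{ for all }j\bigr\}
\]
cover $L$, lie in $O$ and overlap in null sets. Each contains the face of slope $p_i$, and hence points $y_i,y_i'$ of that face with $\|y_i-y_i'\|\ge\sigma$.

All but a fraction $2da$ of $O_i$ lies in both $(1-a)O_i+ay_i$ and $(1-a)O_i+ay_i'$. Let $x\in L$ be such a point, and put $q=T(x)$. The affine function $E(\cdot,q)-E(\cdot,p_i)$ is at least $-t$ on $O_i$, and at most $dt$ at $x$. It is therefore at most $(d+1)t/a$ at $y_i$ and $y_i'$, where it equals $E(\cdot,q)$. So $q\in\Lambda_a$, which proves \eqref{Eq:Ends}.

Partition $L$ according to the least $k\ge1$ with $T(x)\in\Lambda_{2^{-k}}$. Place in one last class all points for which there is no such $k\le\log_2(2/t)$. By \eqref{Eq:Ends} and the bound on $\mu(\Lambda_a)$, each class $L'$ has $\mu(L')\mu(T(L'))\lesssim t$. The result follows from (a).
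\end{proof}

\end{document}
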